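\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\orb}{Orb}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
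\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ws}{W^{\mathrm s}}\newcommand{\Wu}{W^{\mathrm u}}
\newcommand{\Es}{E^{\mathrm s}}\newcommand{\Eu}{E^{\mathrm u}}

\begin{document}

\title{Closing hyperbolic measures inside homoclinic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every hyperbolic ergodic measure on a homoclinic class of a $C^1$-generic diffeomorphism is approximated, together with its support, Lyapunov exponents, and entropy, by basic sets contained in that class. Neither isolation nor domination is assumed. This settles the hyperbolic case of the conjectured ergodic closing lemma inside homoclinic classes. As a consequence, the Lyapunov spectrum and the periodic Lyapunov spectrum of any such class have the same interior.
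\end{abstract}

\maketitle

\section{Introduction}

\subsection{Closing near a class \emph{versus} closing inside it}

Ma\~n\'e's Ergodic Closing Lemma \cite{Man82} implies that every ergodic measure of a $C^1$-generic diffeomorphism is a limit of periodic measures. Abdenur, Bonatti, and Crovisier \cite[Theorem 3.8]{ABC11} showed that the Lyapunov exponents can be made to converge too. If the measure lives on a homoclinic class $H$, the approximating orbits are close to $H$, and they lie in $H$ when $H$ is isolated. In general, however, $H$ is accumulated by other classes, and the closing procedure does not say in which class its orbits fall.

Whether one can always close \emph{inside} $H$ is presented in \cite[Section 4.3]{ABC11} as one of the main open questions of the theory. A positive answer was conjectured by Bonatti \cite{Bon11}. The question matters because the generic description of a homoclinic class is based on its periodic orbits \cite{ABCDW07}, and so it says little about measures which these orbits do not approach.

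Besides the isolated case, the answer is known for hyperbolic measures whose stable and unstable Oseledets bundles form a dominated splitting, see \cite[Proposition 1.4]{Cro11} and \cite{Gel16}. It is also known for certain partially hyperbolic classes with one-dimensional center \cite{BZ19,YZ20}. Horseshoes have recently been constructed with domination replaced by continuity of the splitting \cite{CMZ}. Without a hypothesis of this kind, the theory of Pesin and Katok \cite{Kat80} breaks down. Indeed, there are locally $C^1$-generic diffeomorphisms with hyperbolic measures whose points have trivial stable and unstable sets, and whose chain recurrence classes contain no periodic point \cite{BCS13}.

We show that on homoclinic classes the conclusion of Katok's theorem nevertheless holds for all hyperbolic measures.

\subsection{Measures and spectra of homoclinic classes}

Let $M$ be a closed Riemannian manifold of dimension $m\ge2$ and $f\in\diff^1(M)$. The \emph{homoclinic class} $H(p,f)$ of a hyperbolic periodic point $p$ is the closure of the transverse intersections of the invariant manifolds of its orbit. For such a class $H$, we write $\cM_{\rm erg}(H,f)$ and $\cM_{\rm per}(H,f)$ for the sets of ergodic and of periodic measures supported on $H$.

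An ergodic measure $\mu$ has an entropy $h(\mu)$ and a vector of Lyapunov exponents $L(\mu)=(\lambda_1(\mu),\dots,\lambda_m(\mu))$, listed in nonincreasing order. It is \emph{hyperbolic} if no exponent vanishes. Its \emph{$\mathrm u$-index} is the number of positive exponents. Following D\'iaz, Gelfert, Wang, and Yang \cite{DGWY}, the \emph{Lyapunov spectrum} and the \emph{periodic Lyapunov spectrum} of $H$ are
\[
\cL(H)=\overline{\{L(\mu)\colon\mu\in\cM_{\rm erg}(H,f)\}},\qquad
\cL_{\rm per}(H)=\overline{\{L(\mu)\colon\mu\in\cM_{\rm per}(H,f)\}}.
\]
A \emph{basic set} is a transitive locally maximal hyperbolic set, possibly a periodic orbit.

\subsection{Main results}

\begin{theoremalph}\label{thm:A}
There is a residual set $\cR\subset\diff^1(M)$ with the following property. Let $H$ be any homoclinic class of $f\in\cR$ and let $\mu\in\cM_{\rm erg}(H,f)$ be hyperbolic. Then there are basic sets $\Lambda_n\subset H$ such that
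\begin{enumerate}
\item $\Lambda_n\to\supp(\mu)$ in the Hausdorff topology;
\item $\mu_n\to\mu$ and $L(\mu_n)\to L(\mu)$ for any choice of ergodic measures $\mu_n$ on $\Lambda_n$;
\item $\liminf_n h_{\rm top}(f|_{\Lambda_n})\ge h(\mu)$.
\end{enumerate}
In particular, $\mu$ is a limit of periodic measures supported on $H$.
\end{theoremalph}

Thus the periodic orbits of a class account for all of its hyperbolic measures.

\begin{corollaryalph}\label{cor:B}
Let $H$ be a homoclinic class of $f\in\cR$.
\begin{enumerate}
\item The hyperbolic ergodic measures on $H$ and the periodic orbits in $H$ have the same set of $\mathrm u$-indices.
\item The closure of $\cM_{\rm per}(H,f)$ is the closed convex hull of the hyperbolic ergodic measures on $H$.
\end{enumerate}
\end{corollaryalph}

In \cite{DGWY}, the vectors of $\interior(\cL_{\rm per}(H))$ are realized by ergodic measures, and isolation is assumed in order to pass from $\cL_{\rm per}(H)$ to $\cL(H)$. For the realization statement, this assumption can now be removed.

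\begin{corollaryalph}\label{cor:C}
Let $H$ be a nontrivial homoclinic class of $f\in\cR$. Every vector of $\cL(H)$ with no zero coordinate belongs to $\cL_{\rm per}(H)$, and
\[
\interior(\cL(H))=\interior(\cL_{\rm per}(H)).
\]
This set is convex, and each of its vectors equals $L(\mu)$ for an ergodic measure $\mu$ with $\supp(\mu)=H$.
\end{corollaryalph}

\begin{remark}
We do not prove the whole conjecture. What remains open is the case of ergodic measures with a zero exponent. By Corollary~\ref{cor:B}, the conjecture is equivalent to the statement that these lie in the closed convex hull of the hyperbolic ones.
\end{remark}

\subsection{Further remarks}

By semicontinuity, $\mu$ persists: every $g$ near $f$ has a similar measure on the chain recurrence class of $p$. If $g$ is smooth, Katok's theorem then puts a periodic orbit $O$ similar to $\mu$ in this class. This is not enough, since a chain relation is not robust. One needs true orbits from $p$ to $O$ and from $O$ to $p$, and the perturbation that creates the first may destroy all chains in the other direction.

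To overcome this, we introduce a set of \emph{regular} diffeomorphisms with two properties. First, the measures similar to $\mu$ have a local product structure whose size is uniform over this set. Second, connecting orbits can be created without leaving this set (Theorem~\ref{thm:connect}, the main step). By the first property, a regular diffeomorphism for which these measures occupy as little room as possible has an orbit $O$ that no small regular perturbation removes from the class. By the second, the two connections can then be made one after the other.

Some ingredients have precedents. Smooth approximations are used to bring Pesin theory into $C^1$-generic conservative dynamics in \cite{AB12}. The relation between continuity of exponents and of Oseledets spaces appears in \cite{BP17}, and its use to obtain uniform Pesin blocks in \cite{BuCS}. Lemma~\ref{l:shadow} is a topological form of Katok's shadowing lemma, and Lemma~\ref{l:index} adapts a construction of \cite{ABCDW07}.

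Section~\ref{s:prelim} collects the perturbation tools and defines $\cR$. Regular diffeomorphisms are introduced in Section~\ref{s:regular}, and their connecting lemma is proved in Section~\ref{s:connect}. The last two sections prove Theorem~\ref{thm:A} and its corollaries.

\begin{notation}
Measures converge in the weak$^\ast$ topology, and diffeomorphisms in the $C^1$-topology unless stated otherwise. Smooth means $C^\infty$. We keep the same letter for a hyperbolic set and its continuation, and $\Ws(p),\Wu(p)$ denote the invariant manifolds of the orbit of $p$. The chain recurrence class of $p$ for $g$ is $C(p,g)$; it depends upper semicontinuously on $g$.
\end{notation}

\section{Preliminaries}\label{s:prelim}

\subsection{Approximation by basic sets}

A \emph{type} consists of an open set of compact subsets of $M$ and an open set of probability measures, both from fixed countable bases, a rational number $h$, and rational open intervals $I_1,\dots,I_j$ with multiplicities $m_1+\dots+m_j=m$. The closures of the intervals are pairwise disjoint and do not contain $0$.

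A type \emph{fits} an ergodic measure $\nu$ if $\supp(\nu)$ and $\nu$ lie in the two open sets, $h(\nu)>h$, and $\nu$ has $m_i$ exponents in $I_i$ for each $i$. A basic set $\Lambda$ of $g$ \emph{has} this type if $\Lambda$ and all its invariant measures lie in the two open sets, $h_{\rm top}(g|_\Lambda)>h$, and there are $n\ge1$ and a dominated splitting $T_\Lambda M=\bigoplus E^i$ with $\dim E^i=m_i$ such that $\frac1n\log\|Dg^nv\|\in I_i$ for all unit $v\in E^i$. Having a given type is an open property.

\begin{theorem}[{\cite{Kat80}, in the form given in \cite[Section 3.2]{ACW21}}]\label{thm:katok}
If a type fits an ergodic measure of a smooth diffeomorphism $g$, then $g$ has a basic set of this type.
\end{theorem}

\subsection{Perturbation lemmas}

We use the uniform version \cite[Theorem A]{Wen02} of Hayashi's connecting lemma \cite{Hay97}. The description of the new orbit is part of its construction, see \cite[Section 2.4]{Wan18}.

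\begin{theorem}\label{thm:hayashi}
For every $g\in\diff^1(M)$ and every neighborhood $\cW$ of $g$ there are a neighborhood $\cV$ of $g$ and numbers $N\ge1$, $\varrho>1$, $\delta_*>0$ as follows. Let $g_1\in\cV$, $z\in M$, and $\delta<\delta_*$ be such that the sets $g_1^j(B(z,\varrho\delta))$, $0\le j\le N$, are pairwise disjoint, and let $U$ be their union. Suppose that a forward orbit segment from $x\notin U$ and a backward orbit segment from $y\notin U$ both end in $B(z,\delta)$. Then some $g_2\in\cW$, equal to $g_1$ outside $U$, has an orbit segment from $x$ to $y$ contained in the union of $U$ and the two given segments.
\end{theorem}

\begin{theorem}[\cite{BC04}]\label{thm:BC}
Suppose that all periodic orbits of $g$ are hyperbolic and that $x,y$ lie in the same chain recurrence class. Then $y$ is a forward iterate of $x$ for diffeomorphisms arbitrarily $C^1$-close to $g$.
\end{theorem}

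\begin{theorem}[{\cite[Theorem 1]{BDK12}}]\label{thm:BDK}
Let $p,q$ be saddles of $g$ whose $\mathrm u$-indices differ by one, with $\Wu(p)\cap\Ws(q)\ne\emptyset\ne\Wu(q)\cap\Ws(p)$ and $H(p,g)$ nontrivial. Then $g$ is in the closure of a $C^1$-open set on which $p$ and $q$ lie in the same chain recurrence class.
\end{theorem}

Theorem~\ref{thm:hayashi} also removes any bounded number of jumps, even if they interfere with each other.

\begin{lemma}\label{l:jumps}
Given $g$, $\varepsilon>0$, and $n\ge1$, there are $N,K\ge1$, $\tau_0>0$, and a neighborhood $\cV$ of $g$ as follows. Let $g_1\in\cV$, $\tau<\tau_0$, and let $S_0,\dots,S_k$, $k\le n$, be orbit segments of $g_1$. Suppose that the last point of $S_{i-1}$ and the first point of $S_i$ lie in $B(z_i,\tau)$, where $d(g_1^jz_i,z_i)>K\tau$ for $1\le j\le N$. Suppose also that the first point $x$ of $S_0$ and the last point $y$ of $S_k$ lie outside
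\[
\Delta=\bigcup_{i}\bigcup_{|j|\le N}B(g_1^jz_i,K\tau).
\]
Then some $g_2$, $\varepsilon$-close to $g$ and equal to $g_1$ outside $\Delta$, has an orbit segment from $x$ to $y$ contained in $\Delta\cup\bigcup_iS_i$.
\end{lemma}

\begin{proof}
We argue by induction, there being nothing to do without jumps. Apply Theorem~\ref{thm:hayashi} with $\cW$ the neighborhood obtained for $n-1$, and call its constants $N_1,\varrho$. Extend each $S_i$, $i\ge1$, by $N_1$ backward iterates. For $\delta\ge\tau$, let $i(\delta)\ge1$ be the largest index whose extended segment meets $B(z_1,\delta)$. Fix $D$ large in terms of $N_1$, $\varrho$, and $\|Dg^{\pm1}\|$. Since $i(\cdot)$ is monotone, there is $\delta\in[\tau,D^n\tau]$ with $i(\delta)=i(D\delta)=:i$.

Let $U=\bigcup_{j=0}^{N_1}g_1^j(B(z_1,\varrho\delta))$. No segment after $S_i$ comes within $2\tau$ of $U$, since otherwise its extension would meet $B(z_1,D\delta)$. It follows that the last point of $S_i$ is outside $U$ (if $i=k$, this holds by hypothesis). Theorem~\ref{thm:hayashi} joins $x$ to this point and preserves the later segments. The new diffeomorphism lies in $\cW$, it is $O(\tau)$-close to $g_1$ in the $C^0$-distance, and fewer jumps remain. For $N$ and $K$ large enough, the inductive hypothesis applies, and $U$, the added iterates, and the later perturbations all lie in $\Delta$.
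\end{proof}

The next lemma replaces a perturbation by one whose second derivative is large only near a prescribed set.

\begin{lemma}\label{l:whitney}
There is $C=C(M)$ as follows. Let $X$ be a smooth vector field, $F\subset M$ a compact set, $\sigma\in(0,1)$, and $\omega(x)=\min\{\sigma,d(x,F)\}$. Then there is a smooth vector field $X'$, equal to $X$ near $F$, such that at every $x\notin F$
\[
|X'-X|\le C\omega\,n_X,\qquad \|DX'\|\le C\,n_X,\qquad \|D^2X'\|\le C\|X\|_{C^1}/\omega,
\]
where $n_X(x)$ is the $C^1$-norm of $X$ on $B(x,\sigma)$.
\end{lemma}

\begin{proof}
Using a fixed partition of unity, we may work in a chart. Take a Whitney partition of unity $(\varphi_i)$ on the complement of $F$, subordinate to balls $B(x_i,\omega(x_i)/10)$ of bounded overlap, with $\|D^j\varphi_i\|\le C\omega^{-j}$ for $j\le2$. The field $X''=\sum\varphi_iX(x_i)$ satisfies the three estimates, because $\sum D^j\varphi_i=0$ for $j\ge1$. Choose $s<\sigma$ with $s\|D^2X\|\le\|X\|_{C^1}$. Let $\varphi$ be a cutoff function equal to $1$ on $B(F,s/2)$ and to $0$ outside $B(F,s)$, with $\|D^j\varphi\|\le Cs^{-j}$. Then $X'=X''+\varphi\,(X-X'')$ is as required.
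\end{proof}

\subsection{The residual set $\cR$}\label{ss:R}

For a $g$-invariant measure $\nu$, the quantities
\[
L_i(\nu,g)=\inf_n\frac1n\int\log\|\wedge^iDg^n\|\,d\nu,\qquad 1\le i\le m,
\]
are affine in $\nu$ and upper semicontinuous in $(\nu,g)$. If $\nu$ is ergodic, then $L_i=\lambda_1+\dots+\lambda_i$.

We need a substitute for entropy with the same two properties. Let $\psi=(\psi_1,\dots,\psi_k)$ be a continuous partition of unity. Pick $x$ with law $\nu$ and then, independently, labels $\xi_n$ with laws $\psi(g^nx)$. Writing $\mathsf H$ for Shannon entropy, put
\[
h_\psi(\nu,g)=\inf_n\frac1n\mathsf H(\xi_0,\dots,\xi_{n-1})-\int\mathsf H(\psi(x))\,d\nu(x).
\]
This function is bounded, affine in $\nu$, and upper semicontinuous in $(\nu,g)$. For a finite partition $\mathcal P$, its first term lies between $h(\nu,\mathcal P)-\mathsf H(\mathcal P|\xi_0)$ and $h(\nu,\mathcal P)+\mathsf H(\xi_0|\mathcal P)$. Taking $\mathcal P$ fine gives $h_\psi\le h(\nu)$. Taking $\psi$ close in $L^1(\nu)$ to the indicators of $\mathcal P$ gives $\sup_\psi h_\psi=h(\nu)$, where $\psi$ runs over a fixed countable dense family.

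Choose countably many open sets $\cO\subset\diff^1(M)$, each with a continuation $g\mapsto p$, so that every hyperbolic periodic point of every diffeomorphism occurs in one of them. We may assume that $\Phi_\psi=(L_1,\dots,L_m,h_\psi)$ takes values in a compact cube $Q_\psi$ when $g\in\cO$. Let $\cK_\psi(g)$ be the set of triples $(\Sigma,\nu,t)$, where $\Sigma\subset C(p,g)$ is compact and invariant, $\nu$ is an invariant measure on $\Sigma$, and $t\in Q_\psi$ satisfies $t\le\Phi_\psi(\nu,g)$ coordinatewise. This is a compact set which depends upper semicontinuously on $g$.

Consider also the following countably many open properties of $g\in\cO$:
\begin{itemize}
\item[$(\mathrm a_k)$] $C(p,g)$ robustly contains a saddle of $\mathrm u$-index $k$;
\item[$(\mathrm b_{\mathfrak t})$] $p$ is homoclinically related to a basic set of type $\mathfrak t$.
\end{itemize}
We fix a residual set $\cR$ of Kupka--Smale diffeomorphisms $f$ such that, for every $(\cO,p)$ with $f\in\cO$:
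\begin{itemize}
\item[(R1)] $H(p,f)=C(p,f)$ \cite{BC04}. If this class is nontrivial, then $p$ is homoclinically related to a saddle with \emph{simple spectrum}, that is, with $m$ distinct exponents \cite[Proposition 2.3]{ABCDW07}.
\item[(R2)] Each map $\cK_\psi$ is continuous at $f$.
\item[(R3)] If $f$ is a limit of diffeomorphisms with a given property $(\mathrm a_k)$ or $(\mathrm b_{\mathfrak t})$, then $f$ has that property.
\item[(R4)] For $H=H(p,f)$, the sets $\overline{\cM_{\rm per}(H,f)}$ and $\cL_{\rm per}(H)$ are convex (\cite[Theorem 3.10]{ABC11}, \cite[Corollary 2]{ABCDW07}). Each vector of $\interior(\cL_{\rm per}(H))$ is realized by an ergodic measure with support $H$ \cite[Theorem A]{DGWY}.
\end{itemize}
Property (R4) is used only for the corollaries.

\begin{lemma}\label{l:persist}
Let $f\in\cR$, let $\mu$ be an ergodic measure on $C(p,f)$, and let $g_n\to f$. Then $g_n$ has an ergodic measure $\nu_n$ on $C(p,g_n)$ such that
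\[
\nu_n\to\mu,\quad \supp(\nu_n)\to\supp(\mu),\quad L(\nu_n)\to L(\mu),\quad \liminf h(\nu_n)\ge h(\mu).
\]
\end{lemma}

\begin{proof}
Fix $\psi$. By (R2) and upper semicontinuity, there are invariant compact sets $\Sigma_n\subset C(p,g_n)$ tending to $\supp(\mu)$ and invariant measures $\nu_n'\to\mu$ on them with $\Phi_\psi(\nu'_n,g_n)\to\Phi_\psi(\mu,f)$. As $\mu$ is extremal, the ergodic components of $\nu_n'$ converge to $\mu$ in probability. Hence, on a set of components of probability tending to one, each coordinate of $\Phi_\psi$ is at most its value at $(\mu,f)$ plus $o(1)$. These coordinates are bounded and their averages converge, so they converge in probability. Choose suitable components and use a diagonal argument in $\psi$. The supports converge because they lie in $\Sigma_n$ and the measures converge to $\mu$.
\end{proof}

\section{Regular diffeomorphisms}\label{s:regular}

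Until the end of Section~\ref{s:connect}, we fix $f$, a saddle $p$, and an aperiodic hyperbolic ergodic measure $\mu$. Its $\mathrm u$-index $u$ satisfies $0<u<m$, since otherwise $\mu$ would be carried by a sink or a source.

\subsection{Frames}\label{ss:frames}

Fix $a>\chi>0$ such that $\|Df^{\pm1}\|<e^a$ and $|\lambda_i(\mu)|>5\chi$ for all $i$. Fix an integer $\kappa\ge10^4a/\chi$ and put
\[
\delta_0=\frac{\chi}{100a},\qquad \delta_1=10^{-4}\delta_0,\qquad \delta_2=\frac{\delta_0\delta_1}{100},\qquad \delta_3=\kappa^{-4}\delta_2.
\]
Let $\widehat M$ be the compact bundle of triples $(x,P,Q)$, where $P,Q\subset T_xM$ are subspaces of dimensions $u$ and $m-u$. Diffeomorphisms act on $\widehat M$. A hyperbolic ergodic measure $\nu$ of $\mathrm u$-index $u$ has a lift $\widehat\nu$, given by $x\mapsto(x,\Eu_x,\Es_x)$.

By the theorems of Oseledets, Egorov, and Lusin, there are $n_0\ge1$ and a compact set $\cG_0\subset\widehat M$ with $\widehat\mu(\cG_0)>1-\delta_3/20$ which is a continuous graph of transverse pairs over a set disjoint from $\orb(p)$, and on which
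\begin{equation}\label{e:G1}
\|Df^{n_0}|_Q\|<e^{-5\chi n_0},\qquad \|Df^{-n_0}|_P\|<e^{-5\chi n_0}.
\end{equation}
Let $\cG_i$ be the closed $i\gamma$-neighborhood of $\cG_0$. We take $\gamma>0$ and an open neighborhood $\cU$ of $f$ so small that:
\begin{itemize}
\item $\|Dg^{\pm1}\|<e^a$ on $\cU$, and \eqref{e:G1} holds on $\cG_7$ for compositions of any $n_0$ maps of $\cU$;
\item if $(x,P,Q),(x',P',Q')\in\cG_7$ and $d(x,x')\le\gamma$, then $P$ and $Q'$ are uniformly transverse (after parallel transport);
\item the projection of $\cG_7$ to $M$ is disjoint from a neighborhood of $\orb(p)$ that contains its continuations over $\cU$.
\end{itemize}
We are free to shrink $\cU$ later.

A \emph{frame} is an orbit $(x_n,P_n,Q_n)_{n\in I}$ in $\widehat M$ of a sequence of maps of $\cU$, where $I\subset\mathbb Z$ is an interval. It is a \emph{$g$-frame} if all these maps equal $g$. A time $n$ is \emph{$i$-good} if $(x_n,P_n,Q_n)\in\cG_i$, and \emph{$i$-bad} otherwise. It is \emph{$i$-Pliss} if every subinterval of $I$ containing $n$ has a proportion at most $\delta_0$ of $i$-bad times. We omit $i$ when $i=7$. By the covering lemma for intervals,
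\begin{equation}\label{e:cover}
\#\{\text{times that are not $i$-Pliss}\}\le 2\delta_0^{-1}\,\#\{\text{$i$-bad times}\}.
\end{equation}
If $[n,n']$ contains $b$ bad times, then
\begin{equation}\label{e:rates}
\|Dg^{n'-n}|_{Q_n}\|,\ \|Dg^{n-n'}|_{P_{n'}}\|\le Ce^{-5\chi(n'-n)+6ab},
\end{equation}
where powers of $g$ stand for the corresponding compositions. To see this, advance by $n_0$ steps from each good time and by one step from each bad time.

\begin{lemma}\label{l:agree}
There is $n_1$ as follows. Let $\cF,\cF'$ be frames over the same orbit, and let $n$ be good for $\cF$ and Pliss for $\cF'$. Then $P_k$ is $\gamma/4$-close to $P'_k$ for $k\ge n+n_1$, and $Q_k$ is $\gamma/4$-close to $Q_k'$ for $k\le n-n_1$.
\end{lemma}

\begin{proof}
By uniform transversality, $P_n$ is the graph of a uniformly bounded linear map $P_n'\to Q'_n$. By \eqref{e:rates}, the corresponding map at time $k$ has norm at most $Ce^{-\chi(k-n)}$. The other assertion is symmetric.
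\end{proof}

An \emph{$\ell$-window} is an interval of $\ell$ consecutive times.

\begin{lemma}\label{l:glue}
Let $i\le5$, $\delta\le\delta_0/100$, and let $\ell$ be large. Consider an orbit in $M$ over an interval $I$ of length at least $2\ell$. Suppose that each $\ell$-window of $I$ carries a frame with at most $\delta\ell$ times that are $i$-bad. Then $I$ carries a frame with at most $10\delta\ell$ times that are $(i+1)$-bad in each $\ell$-window.
\end{lemma}

\begin{proof}
By compactness we may assume that $I$ is finite. Cover it by $\ell$-windows $W_0,\dots,W_k\subset I$, each shifted from the previous one by an amount in $[\ell/4,\ell/2]$. Call their frames $(P^j,Q^j)$. Extend $P^0$ and $Q^k$ to invariant fields $P$ and $Q$ on $I$.

By \eqref{e:cover}, the first eighth of $W_j$ contains a time that is Pliss for the frame of $W_j$ and $i$-good for that of $W_{j-1}$. By Lemma~\ref{l:agree} and induction, $P$ is $\gamma/4$-close to $P^j$ on $W_j$ minus its first quarter. Symmetrically, $Q$ is $\gamma/4$-close to $Q^j$ on $W_j$ minus its last quarter. So at each time of $I$, the pair $(P,Q)$ is $\gamma$-close to the frame of some $W_j$. An $\ell$-window meets at most ten of the $W_j$.
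\end{proof}

\subsection{Shadowing}

Let $g_x=\exp_{g(x)}^{-1}\circ\, g\circ\exp_x$. Given a constant $\eta>0$, fixed in the next lemma, we say that $g$ is \emph{$(\rho,j)$-flat at $x$} if
\begin{equation}\label{e:flat}
|g_x(v)-Dg(x)v|<\eta\rho\, e^{-3\chi j/2}\qquad\text{whenever } |v|\le\rho\, e^{-\chi j},
\end{equation}
and the same holds for $g^{-1}$.

A \emph{chain of frames} is a list of $g$-frames over intervals $I_1,\dots,I_k$, $k\ge2$, such that, for each $j<k$, the right end of $I_j$ and the left end of $I_{j+1}$ are Pliss times. These ends are the \emph{hinges}, and the distance between their base points is a \emph{gap}. The two outer ends may be infinite. For $n\in I_j$, let $d_n$ be the distance from $n$ to the nearest hinge of $I_j$.

\begin{lemma}\label{l:shadow}
There are $\eta,c,\rho_0\in(0,1)$ and $n_2$ as follows. Let $g\in\cU$ and $\rho\le\rho_0$. Consider a chain of $g$-frames of lengths at least $n_2$, with gaps at most $c\rho$, such that $g$ is $(\rho,d_n)$-flat at each base point $x_n$. Then some orbit of $g$ follows these frames in turn, at distance at most $\rho e^{-\chi d_n}$ from $x_n$.
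\end{lemma}

\begin{proof}
We first solve a linear problem. Let errors $e_n$ with $|e_n|\le Ee^{-3\chi d_n/2}$ be given, together with a vector of norm at most $E$ at each pair of hinges. We look for $v_n\in T_{x_n}M$ satisfying $v_{n+1}=Dg\,v_n+e_n$ in each $I_j$, and whose two values at each pair of hinges differ by the given vector.

Between two times $n,k$ of $I_j$ there are at most $\delta_0(d_k+|n-k|+1)$ bad times. Moreover, there is a good time within $\delta_0(d_k+1)$ of $k$, so the angle between $P_k$ and $Q_k$ is at least $C^{-1}e^{-2a\delta_0d_k}$. Propagate the $Q$-component of each error forward and its $P$-component backward. By \eqref{e:rates}, this gives a solution on $I_j$ with
\[
|v_n|\le C\sum_ke^{8a\delta_0d_k}\,e^{-4\chi|n-k|}\,|e_k|\le CEe^{-\chi d_n}.
\]
At each pair of hinges, add a $P$-valued homogeneous solution on the left and a $Q$-valued one on the right. By uniform transversality, they produce any required difference, with uniform bounds. Their effect on the neighboring hinges is smaller by a factor $Ce^{-4\chi n_2}$. For $n_2$ large, we thus obtain a solution which is linear in the data and satisfies $|v_n|\le C_1Ee^{-\chi d_n}$.

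The sequences with $|v_n|\le\rho e^{-\chi d_n}$ form a compact convex set in the product topology. The condition that $(\exp_{x_n}v_n)$ be an orbit is the above problem with data depending continuously on $(v_n)$. By \eqref{e:flat}, these data have size $E\le(\eta+c+C\rho)\rho$, which is at most $\rho/C_1$ if $\eta,c,\rho_0$ are small. The Schauder--Tychonoff theorem gives a solution.
\end{proof}

\subsection{The set of regular diffeomorphisms}

For $g\in\cU$, let $Y(g)$ be the set of points $x_0$ admitting a $g$-frame over $\mathbb Z$ with a proportion at most $\delta_3$ of $1$-bad times in $[-j,j]$ for every $j\ge0$. This set is compact and depends upper semicontinuously on $g$.

\begin{definition}
For $\rho\le\rho_0$, the set $\cS_\rho$ of \emph{$\rho$-regular} diffeomorphisms consists of the smooth $g\in\cU$ which are $(\rho,|n|)$-flat at $g^n(x)$ for all $x\in Y(g)$ and $n\in\mathbb Z$.
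\end{definition}

\begin{remark}\label{r:open}
A $C^2$-bound on $g^{\pm1}$ implies $(\rho,j)$-flatness at all points for all $j$ if $\rho$ is small, and for all large $j$ if $\rho$ is given. Hence $\cS_\rho\neq\emptyset$ for small $\rho$. For fixed $j_1$, the conditions with $|n|\le j_1$ are $C^1$-open, by upper semicontinuity of $Y$. Therefore $\cS_\rho$ is stable under \emph{bounded perturbations}: if $g\in\cS_\rho$ and smooth maps $g_n$ converge to $g$ with bounded $C^2$-norms, then $g_n\in\cS_\rho$ for large $n$.
\end{remark}

\begin{lemma}\label{l:product}
Let $g\in\cS_\rho$ and $x,y\in Y(g)$ with $d(x,y)\le c\rho$. If $x\in C(p,g)$ and $y$ is periodic, then $y\in C(p,g)$.
\end{lemma}

\begin{proof}
Time $0$ is Pliss for both frames. Lemma~\ref{l:shadow} gives an orbit asymptotic to that of $x$ in the past and to that of $y$ in the future, and another with the roles exchanged.
\end{proof}

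\begin{lemma}\label{l:lift}
Suppose that $g$ is close enough to $f$ and that $\nu$ is an ergodic measure of $g$ with $(\nu,L(\nu))$ close enough to $(\mu,L(\mu))$. Then $\nu(Y(g))>2/3$. If $\nu$ is periodic, more than $2/3$ of the points of its orbit have continuations in $Y(g')$ for all $g'$ near $g$.
\end{lemma}

\begin{proof}
Let $g_n\to f$, $\nu_n\to\mu$, and $L(\nu_n)\to L(\mu)$. Any limit of $\widehat\nu_n$ is an invariant lift of $\mu$ for which $\log|\det Df|_P|$ has integral $\lambda_1(\mu)+\dots+\lambda_u(\mu)$. Over almost every $x$, the backward Birkhoff average of this function is at most that number, with equality only for $P=\Eu_x$. Hence $P=\Eu_x$ almost surely. Symmetrically $Q=\Es_x$, and so $\widehat\nu_n\to\widehat\mu$.

We may therefore assume that $\widehat\nu(\interior\cG_1)>1-\delta_3/10$. By the maximal ergodic inequality, on a set of measure at least $7/10$ the proportion of times in $[-j,j]$ spent outside $\interior\cG_1$ is at most $\delta_3$ for every $j$. For a hyperbolic periodic orbit this is an open condition.
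\end{proof}

\section{A connecting lemma for regular diffeomorphisms}\label{s:connect}

\begin{theorem}\label{thm:connect}
Let $g\in\cS_\rho$ be Kupka--Smale and let $O\subset C(p,g)$ be a periodic orbit that meets $Y(g)$. Then every $C^1$-neighborhood of $g$ contains some $g'\in\cS_\rho$ for which $\Wu(p)\cap\Ws(O)\ne\emptyset$. The same holds with $\Wu(O)\cap\Ws(p)$ instead.
\end{theorem}

All definitions are symmetric under time reversal, so we only prove the first assertion. Theorem~\ref{thm:BC} gives a connecting orbit, but no control of second derivatives. By Lemma~\ref{l:whitney}, this lack of control can be confined to the vicinity of the connecting orbit. It is then harmless, provided that no orbit of $Y(g')$ follows the connecting orbit for a long time. We arrange this by shortening all long stretches of the connecting orbit that resemble $\mu$. The shortening creates boundedly many jumps, which we place where orbits of $Y(g')$ arrive only after a long time.

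\subsection{Construction of the perturbation}

\noindent{\bf Cells and links.}
Take $\rho_g\le\rho_0$ such that $g$ is $(\rho_g,j)$-flat at all points for all $j$. Partition $M$ into $m_0$ \emph{cells} of diameter less than $c\rho_g/2$. A \emph{link} from one cell to another is a finite $g$-frame of length at least $n_2$ whose two ends are Pliss times, with base points within $c\rho_g/4$ of the respective cells. For each ordered pair of cells that admits a link, we fix one.

\medskip
\noindent{\bf The constants.}
Choose $j_1$ such that, at every point and for $j>j_1$, inequality \eqref{e:flat} holds for $g^{\pm1}$ even after adding $3e^{-2\chi j}$ to its left side. We then choose, in this order:
\begin{itemize}
\item a small $\varepsilon>0$;
\item the numbers $N,K$ given by Lemma~\ref{l:jumps} for $2m_0$ jumps;
\item an integer $t_1$, larger than the period of $O$ and large compared with $m_0(N+n_1)/\delta_1$;
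\item a large integer $\ell$;
\item a perturbation $g_0$ of $g$, described below.
\end{itemize}
Constants $C$ do not depend on $\ell$ or $g_0$, and $o(1)$ denotes a quantity that tends to $0$ as $g_0\to g$ with $\ell$ fixed. Put
\[
T=\kappa\ell,\qquad \tau=e^{-\chi T/2}\le e^{-5000a\ell},\qquad \sigma=e^{-5aT}.
\]
Since $g$ is smooth, its $n$th iterate on $\widehat M$ has Lipschitz constant at most $Ce^{3a|n|}$. We use this to transfer frames between very close orbits.

Let $Z$ be the set of points whose $g$-orbit over $[0,\ell)$ carries a frame with at most $\delta_1\ell$ times that are $2$-bad. For $\ell$ large, $Z$ contains $O$. Also $d(\orb(p),Z)\ge C^{-1}e^{-a\ell}$. The number of periodic points of period at most $t_1$ is finite and independent of $\ell$. So there is $r\in[e^{-10a\ell},e^{-9a\ell}]$ such that
\begin{equation}\label{e:r}
d(q,Z)\notin[r/2,2r]\qquad\text{for every $q$ of period at most }t_1.
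\end{equation}

\medskip
\noindent{\bf A first connection and its runs.}
Fix $o\in O$. Since $O\neq\orb(p)$, the class $C(p,g)$ contains a point $x\in\Wu(p)\setminus\orb(p)$. Theorem~\ref{thm:BC} joins $x$ to $o$ by an arbitrarily small perturbation, whose manifold $\Wu(p)$ passes arbitrarily close to $x$. Applying Theorem~\ref{thm:hayashi} at $x$, we get $g_0$ arbitrarily close to $g$ with $o\in\Wu(p)$. Let $x_n=g_0^n(o)$ for $n\le0$ and $x_n=g^n(o)$ for $n\ge0$.

A \emph{run} is a maximal interval of times $n$ with $d(x_n,Z)\le r$. It is \emph{long} if it contains at least $3T$ times. There are finitely many runs. All are bounded below, and the last one contains $[0,\infty)$.

Each $\ell$-window of a long run $R=[\alpha,\beta]$ carries a frame with at most $\delta_1\ell$ times that are $3$-bad. By Lemma~\ref{l:glue}, $R$ carries a frame $\cF_R$ with at most $10\delta_1\ell$ times that are $4$-bad in each $\ell$-window. An interval in which their proportion exceeds $\delta_0$ is shorter than $\ell$. Hence, by \eqref{e:cover}, each $\ell$-window of $R$ contains a $4$-Pliss time. Choose such times $s<b<b'<s'$ with
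\[
s-\alpha,\ \beta-s'\in[20\ell,21\ell],\qquad b-\alpha,\ \beta-b'\in[T,T+\ell].
\]
For the last run, take instead $s'=\infty$ and any $4$-Pliss time $b'>\max\{0,b+\ell\}$. The cells of $x_b$ and $x_{b'}$ are the \emph{entry cell} and the \emph{exit cell} of $R$.

Cut $[b,b']$ at $4$-Pliss times into intervals of lengths between $\ell$ and $4\ell$. On each of them, $\cF_R$ is $o(1)$-close to a link. So the entry cell is joined to the exit cell by a path of links. After deleting loops, it is joined by a possibly empty path of at most $m_0$ of the \emph{fixed} links. The total length of this path is bounded independently of $\ell$.

\medskip
\noindent{\bf Shortening the long runs.}
Let $R$ be the first long run, and let $R'$ be the last long run with the same entry cell. Form a chain of frames from
\begin{itemize}
\item a $g$-frame $o(1)$-close to $\cF_R$ on $[s(R),b(R)]$,
\item the path of fixed links associated with $R'$,
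\item a $g$-frame $o(1)$-close to $\cF_{R'}$ on $[b'(R'),s'(R')]$.
\end{itemize}
If $R'$ is the last run, the third frame is the restriction of $\cF_{R'}$, which lies over $O$. Replace the part of $(x_n)$ between $s(R)$ and $s'(R')$ by the orbit that Lemma~\ref{l:shadow} provides for this chain, with $\rho_g$ in place of $\rho$. Repeat with the first long run after $R'$, and so on. No entry cell is used twice, so this stops after at most $m_0$ steps.

The result is a sequence of \emph{pieces}, alternately \emph{old} (retained from $(x_n)$) and \emph{new}. Consecutive pieces meet, up to an error less than $\tau/2$, at no more than $2m_0$ \emph{jump points}, each of the form $x_s$ or $x_{s'}$. Every new piece except the last is shorter than $3T$. The last one is within $e^{-\chi(j-3T)}$ of $O$ after $j\ge3T$ steps. Consequently:
\begin{itemize}
\item[(P1)] no piece except the last has $3T$ consecutive points within $r$ of $Z$;
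\item[(P2)] after $\kappa T$ steps, the last piece stays in $B(O,\sigma/5)$, and it converges to $O$.
\end{itemize}

\begin{claim}\label{cl:aperiodic}
Every jump point $z$ satisfies $d(g^jz,z)\ge\sqrt\tau$ for $1\le j\le t_1$. In particular, $d(z,O)\ge\sqrt\tau/C$.
\end{claim}

\begin{proof}
Otherwise, since the fixed points of $g^j$ are hyperbolic, $z$ is within $C\sqrt\tau$ of one of them. Suppose that $z=x_s$ belongs to the run $[\alpha,\beta]$. Then $x_{\alpha-1}$ and $x_{\alpha-1+j}$ are both within $C\sqrt\tau e^{22a\ell}+o(1)<r/2$ of a single fixed point of $g^j$. As $d(x_{\alpha-1},Z)>r\ge d(x_{\alpha-1+j},Z)$, this contradicts \eqref{e:r}. For $z=x_{s'}$, use the times $\beta+1$ and $\beta+1-j$.
\end{proof}

\noindent{\bf Removing the jumps.}
If $d(x_n,O)\le2\sigma$, then $[n-4T,n+4T]$ lies in a run. So the old pieces avoid $B(O,2\sigma)$. Let $g_1$ be $o(1)$-close to $g$, equal to $g$ on $B(O,\sigma)$, and equal to $g_0$ outside $B(O,2\sigma)$. The old pieces are orbits of $g_1$. We replace each new piece by an $o(1)$-close orbit of $g_1$, leaving the last piece unchanged after $\kappa T$ steps. Properties (P1) and (P2) still hold.

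Apply Lemma~\ref{l:jumps}, with initial point far back in the first piece and final point far ahead in the last. This is allowed by Claim~\ref{cl:aperiodic}, which also shows that the set $\Delta$ of that lemma is disjoint from $B(O,\sigma)$. Moreover, $\Delta$ avoids a neighborhood of $\orb(p)$, because the jump points lie in the projection of $\cG_4$. We obtain $g_2$, which is $\varepsilon$-close to $g$ and equal to $g_1$ outside $\Delta$, with an orbit $\Gamma\subset\Wu(p)\cap\Ws(O)$. Every point of $\Gamma\setminus\Delta$ belongs to a piece, and the finite ends of the pieces lie in $\Delta$. Hence:
\begin{itemize}
\item[(P3)] every segment of $\Gamma$ that avoids $\Delta$ is a segment of one piece.
\end{itemize}

\medskip
\noindent{\bf Smoothing.}
Approximate $g_2$ by a smooth diffeomorphism equal to $g$ on $B(O,\sigma/2)$, and restore the connection by a small perturbation near one point of $\Gamma$ outside $B(O,\sigma)$. We can do this so that the map changes by $o(1)$ and the new connecting orbit $\Gamma'$ is $o(1)$-close to $\Gamma$ at all times. Write the resulting map as $g\circ\exp X$. Apply Lemma~\ref{l:whitney} with $F=\overline{\Gamma'}$ and scale $\sigma/10$, and let $g'=g\circ\exp X'$. Then $\Gamma'$ is a connecting orbit of $g'$, and:
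\begin{itemize}
\item[(S1)] the $C^1$-distance from $g'$ to $g$ tends to $0$ with $\varepsilon$, uniformly in the later choices, and the $C^0$-distance is at most $C\tau$;
\item[(S2)] outside $B(\Delta,\sigma)$ the $C^1$-distance is $o(1)$, and $g'=g$ on $B(O,\sigma/3)$;
\item[(S3)] $\|D^2g'(x)\|\le C/\min\{\sigma,d(x,\Gamma')\}$.
\end{itemize}

\subsection{Orbits resembling $\mu$ avoid the jumps}

Each jump point has a nearby iterate that is far from $Z$. This is a statement about $Dg$, whereas $Y(g')$ is defined through $Dg'$, and the two derivatives differ on $\Delta$. The next claim shows that this difference does not matter. It is the reason for placing the jumps at Pliss times.

\begin{claim}\label{cl:avoid}
Let $\cF$ be a $g'$-frame over an orbit $(y_n)$ on $[t-100\ell,t+100\ell]$, with at most $\delta_2\ell$ times that are $1$-bad. Then $y_t\in Z$ and $d(y_t,\Delta)\ge e^{-40a\ell}$.
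\end{claim}

\begin{proof}
Assume $t=0$ and let $w_n=g^n(y_0)$. We will prove that
\begin{equation}\label{e:inZ}
w_n\in Z\qquad\text{for }|n|\le30\ell.
\end{equation}
This suffices. Indeed, if $d(y_0,\Delta)<e^{-40a\ell}$, then some $w_n$ with $|n|\le22\ell$ is within $r$ of a point $x_{\alpha-1}$ or $x_{\beta+1}$ adjacent to a run, and these points are at distance greater than $r$ from $Z$.

Call $n$ a \emph{hit} if $y_n$ is within $\tau^{2/3}$ of a jump point. By Claim~\ref{cl:aperiodic}, two hits of the same jump point are more than $t_1$ apart. So there are at most $2m_0(201\ell/t_1+1)$ hits. A time is \emph{free} if it is not within $N$ of a hit. At free times $y_n\notin B(\Delta,\sigma)$.

By (S1), $d(w_n,y_n)\le C\tau e^{100a\ell}$. Using also (S2), we can transfer two kinds of frames to $g$-frames over $(w_n)$, with errors less than $\gamma/4$:
\begin{itemize}
\item on each interval of free times, the frame $\cF$;
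\item on $[n-3\ell,n+3\ell]$, for a hit $n$, the frame $\cF_R$ around the corresponding jump point. The transferred frame has at most $10\delta_1\ell$ times that are $5$-bad in each $\ell$-window, and $n$ is $5$-Pliss for it.
\end{itemize}
Each $\ell$-window of $[-50\ell,50\ell]$ is covered by a frame of one of these kinds. By Lemma~\ref{l:glue}, this interval carries a $g$-frame $\cF^*$ with at most $100\delta_1\ell$ times that are $6$-bad in each $\ell$-window. To improve this bound, we show that $\cF^*$ is close to $\cF$ at most times.

Let $n$ be a hit with $|n|\le46\ell$. By \eqref{e:cover}, each of $[n-3\ell,n-2\ell]$ and $[n+2\ell,n+3\ell]$ contains a time that is good for $\cF^*$ and Pliss for the transferred frame. By Lemma~\ref{l:agree}, the two frames are $\gamma$-close on $[n-\ell,n+\ell]$. Therefore
\begin{equation}\label{e:hitPliss}
n\text{ is a Pliss time of $\cF^*$ restricted to }[n-\ell,n+\ell].
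\end{equation}

Let $E$ be the set of times that are not $1$-Pliss for $\cF$. By \eqref{e:cover}, $\#E\le\delta_1\ell/50$. Let $I$ be a maximal interval of free times in $[-45\ell,45\ell]$. Call a time of $I\setminus E$ \emph{common} if it is good for $\cF^*$. Suppose that $I$ begins $N+1$ steps after a hit and that its first $j\le\ell/2$ times are not common. By \eqref{e:hitPliss},
\[
j\le\#(E\cap I)+\delta_0(j+N+1),\qquad\text{hence}\qquad j\le2\#(E\cap I)+N+1.
\]
The last bound is smaller than $\ell/4$, so it holds without the restriction on $j$. The same estimate holds at the right end of $I$ if a hit follows. If an end of $I$ is $\pm45\ell$, the counts above give a common time within $\ell$ of it, unless $I$ is shorter than $\ell$.

Apply Lemma~\ref{l:agree} at the first and the last common times of $I$. Between them, except for $2n_1$ times, $\cF^*$ is $\gamma$-close to $\cF$. Thus the number of $2$-bad times of $\cF^*$ in $[-40\ell,40\ell]$ is at most
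\[
\delta_2\ell+4\#E+(4N+2n_1+3)\,(\#\{\text{hits}\}+1).
\]
By the choice of $t_1$, this is at most $\delta_1\ell$ for large $\ell$. This proves \eqref{e:inZ}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:connect}}

It remains to prove that $g'\in\cS_\rho$. Take $y_0\in Y(g')$ with its frame, and let $y_n=(g')^n(y_0)$ and $J=\kappa^3\ell$. We check \eqref{e:flat} for $g'$ at $y_n$ with $j=|n|$. The estimates below also hold on balls larger by a fixed factor, so they give the condition for $(g')^{-1}$ as well.

\medskip
\noindent{\bf The times $|n|\le j_1$.}
These are covered by (S1) and Remark~\ref{r:open}, if $\varepsilon$ is small.

\medskip
\noindent{\bf The times $j_1<|n|\le J$.}
The interval $[-2J,2J]$ has at most $5\delta_3J\le\delta_2\ell$ times that are $1$-bad. By Claim~\ref{cl:avoid}, $d(y_n,\Delta)\ge e^{-40a\ell}$. So $g'$ and $g$, and their derivatives, are $o(1)$-close at $y_n$.

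If $B(y_n,e^{-\chi|n|})$ is disjoint from $B(\Delta,\sigma)$, then $d(g',g)=o(1)$ on this ball. Otherwise $e^{-\chi|n|}\ge e^{-41a\ell}$, and so $d(g',g)\le C\tau\le e^{-2\chi|n|}$. In both cases, for $g_0$ close enough to $g$, the left side of \eqref{e:flat} for $g'$ exceeds that for $g$ by at most $3e^{-2\chi|n|}$. The choice of $j_1$ gives flatness.

\medskip
\noindent{\bf The times $|n|>J$.}
Here $e^{-\chi|n|/10}$ is much smaller than $\sigma$. If $d(y_n,O)<\sigma/4$, then $g'=g$ on the relevant ball and we are done. Otherwise we claim that
\begin{equation}\label{e:far}
d(y_n,\Gamma')\ge e^{-\chi|n|/5}.
\end{equation}
By (S3), this bounds the left side of \eqref{e:flat} by $Ce^{\chi|n|/5-2\chi|n|}$, which is enough when $\ell$ is large.

Suppose that \eqref{e:far} fails. Then $(y_t)$ stays within $e^{-\chi|n|/10}$ of a segment of $\Gamma'$ during the interval $[n-k,n]$, where $k=\lfloor\chi|n|/(10a)\rfloor$. This interval has at most $5\delta_3|n|$ times that are $1$-bad. It contains at least $100|n|/(\kappa^3\ell)$ disjoint blocks of length $2\kappa T$. So one of these blocks has at most $\delta_2\ell$ such times.

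By Claim~\ref{cl:avoid}, there are more than $\kappa T$ consecutive times $t\le n$ at which $y_t\in Z$ and $d(y_t,\Delta)\ge e^{-40a\ell}$. The corresponding points of $\Gamma$ are within $r$ of $Z$ and outside $\Delta$. By (P3) and (P1), they belong to the last piece. By (P2), from then on $\Gamma$ stays in $B(O,\sigma/5)$, where $g_2=g$. This contradicts $d(y_n,O)\ge\sigma/4$, and proves \eqref{e:far} and the theorem. \qed

\section{Proof of Theorem~\ref{thm:A}}

Let $f\in\cR$, $H$, and $\mu$ be as in the theorem. If $\mu$ is periodic, take $\Lambda_n=\supp(\mu)$. So assume that $\mu$ is aperiodic, and fix a type $\mathfrak t$ that fits $\mu$. It suffices to find a basic set of type $\mathfrak t$ in $H$. By (R1), $H=C(p,f)$ for a saddle $p$ with simple spectrum. We use the objects of Section~\ref{s:regular} associated with $f$, $p$, and $\mu$.

\subsection{A basic set that cannot be removed from the class}

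\begin{proposition}\label{p:minimal}
For every sufficiently small $\cU$ there are $\rho>0$, a diffeomorphism $g\in\cS_\rho$, a basic set $\Lambda$ of $g$ of type $\mathfrak t$, a periodic orbit $O\subset\Lambda$, and a $C^1$-neighborhood $\cV\subset\cU$ of $g$ such that
\[
O\subset C(p,g')\quad\text{and}\quad O\cap Y(g')\neq\emptyset\qquad\text{for every }g'\in\cS_\rho\cap\cV.
\]
\end{proposition}

\begin{proof}
Choose $\rho$ with $\cS_\rho\ne\emptyset$. Cover $M$ by finitely many closed sets of diameter less than $c\rho/2$. Say that $g$ \emph{occupies} one of them if it meets $Y(g)\cap C(p,g)$. Take $g\in\cS_\rho$ that occupies as few sets as possible. By upper semicontinuity, nearby diffeomorphisms occupy no further set. By minimality, those in $\cS_\rho$ occupy exactly the same sets as $g$.

If $\cU$ is small, Lemma~\ref{l:persist} gives an ergodic measure $\nu$ on $C(p,g)$ which $\mathfrak t$ fits and to which Lemma~\ref{l:lift} applies. Theorem~\ref{thm:katok}, applied to finer types, gives a basic set $\Lambda$ of type $\mathfrak t$ with a periodic orbit $O$ whose measure and exponents are as close as we wish to those of $\nu$. Then more than half of $O$ lies within $c\rho$ of $Y(g)\cap\supp(\nu)$. By Lemma~\ref{l:lift}, one of these points, say $o$, has its continuation in $Y(g')$ for every $g'$ near $g$.

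By Lemma~\ref{l:product}, $o\in C(p,g)$. So $g$ occupies a set containing $o$, and every nearby $g'\in\cS_\rho$ occupies it too. The continuation of $o$ is then within $c\rho$ of a point of $Y(g')\cap C(p,g')$. Applying Lemma~\ref{l:product} again, we get $O\subset C(p,g')$.
\end{proof}

\subsection{Saddles of intermediate index}

The $\mathrm u$-indices of $p$ and $O$ may differ by more than one, and then Theorem~\ref{thm:BDK} does not apply. We deal with this by a construction that uses only bounded perturbations.

\begin{lemma}\label{l:index}
Let $g$ be smooth, with saddle orbits $\orb(p)$ and $O$ of $\mathrm u$-indices $k$ and $u\le k-2$, where $p$ has simple spectrum. Assume that $\Wu(p)\pitchfork\Ws(O)\ne\emptyset$ and $\Wu(O)\cap\Ws(p)\ne\emptyset$. Then finitely many arbitrarily small bounded perturbations produce a saddle $q$ of $\mathrm u$-index $k-1$ with $\Wu(p)\pitchfork\Ws(q)\ne\emptyset$ and $\Wu(q)\pitchfork\Ws(O)\ne\emptyset$.
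\end{lemma}

\begin{proof}
Replacing a smooth map by its affine part on a small ball, with a standard cutoff, is a bounded perturbation. So we may assume that $g$ is linear in charts around the two orbits, with return maps $A$ at $p$ and $B$ at a point of $O$. The transverse connection persists, and a $C^\infty$-small perturbation restores the other one. In the same way, we may assume that the transitions between the charts along the two connections are locally affine:
\[
y+w\mapsto y'+U_1w,\qquad z+w\mapsto z'+U_2w,
\]
where $y\in\Eu(A)$, $y'\in\Es(B)$, $z\in\Eu(B)$, and $z'\in\Es(A)$.

Write $s_j$ for the $j$th largest singular value. The $(k-1)$th and $k$th exponents of $A$ are positive and distinct, and those of $B$ are negative. Hence there are $n,n'\to\infty$ such that
\[
s_{k-1}(A^n)\,s_{k-1}(B^{n'})\to\infty,\qquad s_k(A^n)\,s_k(B^{n'})\to0.
\]
Pass to a subsequence along which, for each $j$, the operators $\wedge^jA^n$ and $\wedge^jB^{n'}$, divided by their norms, converge to limits $A_j$ and $B_j$. Since $p$ has simple spectrum, $A_j$ has rank one. The trace of $A_j(\wedge^jU_2)B_j(\wedge^jU_1)$ is a nonzero polynomial in $(U_1,U_2)$, because decomposable vectors span $\wedge^j\mathbb R^m$. After a $C^\infty$-small perturbation, all these traces are nonzero, and $U_1$ sends the sum of the $u$ leading eigenlines of $A$ to a complement of $\Es(B)$.

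Consider the passage from $z'+A^{-n}y$ to $q=A^nz'+y$ and the passage from $y'+B^{-n'}z$ to $B^{n'}y'+z$. Composing the transitions with translations that tend to zero, we join them into a periodic orbit. Its return derivative at $q$ is $A^nS$, where $S=U_2B^{n'}U_1$.

After division by $\|\wedge^jA^n\|\,\|\wedge^jB^{n'}\|$, both $\wedge^j(A^nS)$ and $\wedge^j(SA^n)$ converge to rank one operators of nonzero trace. Hence the $j$th eigenvalue of $A^nS$ has modulus comparable to $s_j(A^n)s_j(B^{n'})$, and $q$ has $\mathrm u$-index $k-1$. Moreover, the spectral projections of $A^nS$ and $SA^n$ stay bounded. So the unit eigenvectors $v_j$ of $A^nS$ are uniformly independent, as are the directions of the vectors $Sv_j$. The span of $v_1,\dots,v_j$ converges to the sum of the $j$ leading eigenlines of $A$. Finally, $|Sv_1\wedge\dots\wedge Sv_j|$ is comparable to $\|\wedge^jB^{n'}\|$, whence
\[
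|Sv_j|\asymp s_j(B^{n'}),\qquad |A^{-n}v_j|\asymp s_j(A^n)^{-1}.
\]

During a passage near a hyperbolic linear saddle, the norm of a vector is bounded by a constant times the larger of its norms at the two ends. Thus the forward iterates of $v\in\operatorname{span}(v_{k+1},\dots,v_m)$ and the backward iterates of $v\in\operatorname{span}(v_1,\dots,v_u)$ are bounded by $C|v|$ and tend to zero, where $C$ is independent of $n$ and $n'$. So discs of uniform size through $q$ in these two spaces lie in $\Ws(q)$ and $\Wu(q)$, respectively. For large $n$, the first disc crosses the local manifold $\Wu(p)$ transversely. The image of the second under the transition crosses the local manifold $\Ws(O)$ transversely.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:A}}

Take $\cU$ arbitrarily small and apply Proposition~\ref{p:minimal}. Shrink $\cV$ so that $\Lambda$ keeps the type $\mathfrak t$ throughout $\cV$. By Remark~\ref{r:open} and the Kupka--Smale theorem, Theorem~\ref{thm:connect} can be applied arbitrarily close to any element of $\cS_\rho\cap\cV$, and it yields another element of this set. Let $k$ be the $\mathrm u$-index of $p$. By symmetry, assume that $k\ge u$.

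Theorem~\ref{thm:connect} and a $C^\infty$-small perturbation give an element of $\cS_\rho\cap\cV$ with $\Wu(p)\pitchfork\Ws(O)\ne\emptyset$. By Proposition~\ref{p:minimal}, $O$ is still in the chain recurrence class of $p$. A second application of Theorem~\ref{thm:connect}, small enough to keep this transverse intersection, gives $\Wu(O)\cap\Ws(p)\neq\emptyset$ as well. There are three cases.

If $k=u$, we make the second intersection transverse too. Then $p$ is homoclinically related to $\Lambda$, which is property $(\mathrm b_{\mathfrak t})$.

If $k=u+1$, then Theorem~\ref{thm:BDK} gives a diffeomorphism in $\cU$ with property $(\mathrm a_{k-1})$. It applies because the homoclinic class of $p$ remains nontrivial near $f$.

If $k\ge u+2$, then Lemma~\ref{l:index} gives an element of $\cS_\rho\cap\cV$ with a saddle $q$ of $\mathrm u$-index $k-1$ and transverse connections from $p$ to $q$ and from $q$ to $O$. This may have broken the connection from $O$ to $p$, but Theorem~\ref{thm:connect} creates it again. By the $\lambda$-lemma, $\Wu(q)$ accumulates on $\Wu(O)$. So a small local perturbation gives $\Wu(q)\cap\Ws(p)\ne\emptyset$, and Theorem~\ref{thm:BDK} again gives property $(\mathrm a_{k-1})$.

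Since $\cU$ is arbitrarily small, (R3) shows that $f$ itself has property $(\mathrm b_{\mathfrak t})$ if $k=u$, and property $(\mathrm a_{k-1})$ if $k>u$. In the latter case, (R1) provides a saddle in $H$ with simple spectrum and $\mathrm u$-index $k-1$, whose class is $H$. We start again with this saddle in place of $p$. After finitely many steps we reach $k=u$, and $H$ contains a basic set of type $\mathfrak t$. \qed

\section{Measures and spectra: proofs of Corollaries~\ref{cor:B} and \ref{cor:C}}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The periodic measures of $f$ are hyperbolic. Conversely, by Theorem~\ref{thm:A}, each hyperbolic ergodic measure on $H$ is a limit of periodic measures on $H$ of the same $\mathrm u$-index. This gives the first item. The second follows because $\overline{\cM_{\rm per}(H,f)}$ is convex, by (R4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
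A vector of $\cL(H)$ with no zero coordinate is a limit of vectors $L(\mu)$ with $\mu$ ergodic and hyperbolic. By Theorem~\ref{thm:A}, it belongs to the closed set $\cL_{\rm per}(H)$. Such vectors are dense in $\interior(\cL(H))$. Therefore
\[
\interior(\cL(H))\subset\cL_{\rm per}(H)\subset\cL(H),
\]
and the two interiors coincide. The remaining assertions follow from (R4).
\end{proof}

\end{document}
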